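\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4,times}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,{\mathrm d}x}
\newcommand{\dg}{\,{\mathrm d}\gamma}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Calder\'on--Zygmund theory for non-uniformly elliptic problems\\ with $(p,q)$-growth and nearly linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Calder\'on--Zygmund estimates for the scalar local minimizers of
\[
\mathcal F(u,\Omega)=\int_\Omega \big(F(x,Du)-g(x)\cdot Du\big)\dx
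\]
with no bound on the ellipticity ratio of $F$. If $F$ has $(p,q)$-growth and is $\alpha$-H\"older continuous in $x$, then $|g|^{p'}\in L^s_{\loc}$ implies $|Du|^p\in L^s_{\loc}$ for every $s\in(1,\infty)$, under the sharp condition $q/p<1+\alpha/n$, or $q<p+\alpha$ for bounded minimizers. For autonomous integrands on convex domains no growth condition from above is needed. At nearly linear growth we find the optimal moduli of continuity of the coefficients: vanishing log-H\"older for integrability of $Du$ to every power, and Dini for Lipschitz regularity. The main tool is a Lipschitz truncation that increases no convex energy.
\end{abstract}

\section{Introduction}

{\it If we do not succeed in solving a mathematical problem, the reason frequently consists in our failure to recognize the more general standpoint from which the problem before us appears only as a single link in a chain of related problems.}

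\medskip

This remark of Hilbert \cite{H} describes well the history of gradient estimates. In 1952 Calder\'on and Zygmund \cite{CZ} created the theory of singular integrals, which shows that for $\Delta u=\operatorname{div}g$ the gradient of $u$ is as integrable as $g$. Thirty years later Iwaniec \cite{I} found that this principle does not depend on linearity. For minimizers of
\begin{equation}\label{functional}
\mathcal F(u,\Omega)=\int_\Omega \big(F(x,Du)-g(x)\cdot Du\big)\dx
\end{equation}
with $F=|\xi|^p$, $p>1$, one has
\begin{equation}\label{CZ}
|g|^{p'}\in L^s_{\loc}\quad\Longrightarrow\quad |Du|^p\in L^s_{\loc},\qquad 1<s<\infty .
\end{equation}
Together with \cite{DBM,CP,AM07}, this was the origin of the nonlinear Calder\'on--Zygmund theory. Its method is to compare $u$ on small balls with solutions of the homogeneous equation, and to use scale invariant Lipschitz estimates for the latter.

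Such estimates are lost in the non-uniformly elliptic setting. Under the $(p,q)$-growth conditions of Marcellini \cite{M89,M91},
\[
|\xi|^{p-2}\,\mathbb I\lesssim F_{\xi\xi}(x,\xi)\lesssim|\xi|^{q-2}\,\mathbb I\qquad\text{for }|\xi|\ge1,
\]
the ratio of the extreme eigenvalues of $F_{\xi\xi}$ may grow like $|\xi|^{q-p}$, and each comparison costs a power of the gradient. Much of the classical theory has nevertheless been recovered. Lipschitz bounds are known for autonomous integrands \cite{BS}, for data in non-divergence form \cite{BM}, and for Sobolev coefficients (see \cite{EMMP} and its references). De Filippis and Mingione \cite{DM23,DM25} established the Schauder theory for $\alpha$-H\"older coefficients in the sharp range $q/p<1+\alpha/n$. For $g=0$ they also proved that bounded minimizers of the relaxed functional lie in every $W^{1,s}_{\loc}$ if $q<p+\alpha\min\{1,p/2\}$.

In these results some regularity of the data pays for the powers that are lost. In \eqref{CZ} the field $g$ is only measurable, and there is nothing to pay with. The implication is known for variable exponent and double phase energies \cite{AM05,CM}, but there each frozen integrand $F(x_0,\cdot)$ is uniformly elliptic. As far as we know, it has remained open under general $(p,q)$-growth, even for autonomous integrands and $q$ arbitrarily close to $p$.

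A related difficulty occurs at nearly linear growth, $F\approx|\xi|\log(1+|\xi|)$, where the ellipticity ratio grows logarithmically. Lipschitz regularity is known for H\"older coefficients \cite{DM23b,DDH}. Eleuteri and Passarelli di Napoli \cite{EP} recently obtained it for radial integrands with
\begin{equation}\label{EP}
|F_{\xi x}(x,\xi)|\le h(x)\log(1+|\xi|),\qquad h\in L^n\log^{\sigma n}L,
\end{equation}
where $\sigma>4$ ($\sigma>9/2$ if $n=2$). Their question, how much roughness in $x$ a given loss of ellipticity can tolerate, is the starting point of this paper. Our answer is that, for scalar minimizers, the largest eigenvalue of $F_{\xi\xi}$ plays no role. Only the convexity from below has to be weighed against the dependence on $x$.

We now give the assumptions. Throughout, $\Omega\subset\R^n$ is bounded and open, $n\ge2$, and $F:\Omega\times\R^n\to[0,\infty)$ is continuous, convex in $\xi$, with $F(x,0)=0$. In the $(p,q)$ setting we suppose that $F(x,\cdot)\in C^1(\R^n)\cap C^2(\{|\xi|>1\})$ and
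\begin{gather}
|F_\xi(x,\xi)|\le\Lambda(1+|\xi|)^{q-1},\tag{F1}\\
\langle F_{\xi\xi}(x,\xi)\mu,\mu\rangle\ge\nu|\xi|^{p-2}|\mu|^2\quad\text{for }|\xi|>1,\tag{F2}\\
|F_\xi(x,\xi)-F_\xi(y,\xi)|\le\Lambda|x-y|^\alpha(1+|\xi|)^{q-1},\tag{F3}
\end{gather}
where $1<p\le q$, $0<\alpha\le1$ and $\nu,\Lambda>0$.

\begin{definition}
A function $u\in W^{1,1}_{\loc}(\Omega)$ with $F(x,Du)\in L^1_{\loc}(\Omega)$ is a \emph{local minimizer} of \eqref{functional} if $\mathcal F(u,\Omega')\le\mathcal F(u+\varphi,\Omega')$ whenever $\Omega'\Subset\Omega$ is open, $\varphi\in W^{1,1}_0(\Omega')$ and $F(x,Du+D\varphi)\in L^1(\Omega')$.
\end{definition}

In each theorem below, the hypothesis on $g$ makes both integrals finite. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(F1)--(F3)}, let $1<s<\infty$ and $|g|^{p'}\in L^s_{\loc}(\Omega)$, and let $u$ be a local minimizer of \eqref{functional}. Suppose that
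\begin{equation}\label{gap}
\text{either}\quad \frac qp<1+\frac\alpha n,\qquad\text{or}\quad q<p+\alpha\ \text{ and }\ u\in L^\infty_{\loc}(\Omega).
\end{equation}
Then $|Du|^p\in L^s_{\loc}(\Omega)$. Moreover, if $\beta:=1-(q-p)/\alpha>0$, then
\begin{equation}\label{estmain}
\int_{B_{R/2}}|Du|^{sp}\dx\le C\int_{B_R}\Big(|g|^{sp'}+\big(R^{-1/\alpha}|u|\big)^{sp/\beta}+|Du|^p\Big)\dx
\end{equation}
for every ball $B_R\Subset\Omega$ with $R\le1$, where $C=C(n,p,q,\alpha,\nu,\Lambda,s)$.
\end{theorem}

Thus \eqref{CZ} holds, with no loss of integrability, in the whole range of the Schauder theory of \cite{DM25}. We need neither relaxation nor a hypothesis on the Lavrentiev gap. The number $\alpha$ cannot be replaced by a larger one in either part of \eqref{gap}: if $p<n<n+\alpha<q$, there are bounded minimizers with $g=0$ that do not belong to $W^{1,q}_{\loc}$ \cite{ELM}; see also \cite{BDS}.

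In two situations no relation between $p$ and $q$ is required. By a \emph{Young function} we mean an even convex function $G:\R^n\to[0,\infty)$ that vanishes exactly at the origin. It need not be radial, differentiable or strictly convex. We write $G^*$ for its conjugate and $\overline G(t)=\max_{|\xi|\le t}G(\xi)$. The usual $\Delta_2$ and $\nabla_2$ conditions read, for some $\Gamma\ge4$,
\begin{gather}
G(2\xi)\le\Gamma G(\xi),\tag{G1}\\
G(\Gamma\xi)\ge2\Gamma G(\xi).\tag{G2}
\end{gather}

\begin{theorem}\label{nogap}
Let $G$ be a Young function satisfying {\rm(G1)} and {\rm(G2)}, let $1<s<\infty$ and let $G^*(g)\in L^s(\Omega)$.
\begin{itemize}
\item[\rm(a)] Let $\Omega$ be convex and $F(\xi)=G(\xi)+H(\xi)$, where $H:\R^n\to[0,\infty)$ is any convex function with $H(0)=0$. Every minimizer $u$ of \eqref{functional} in $W^{1,1}_0(\Omega)$ satisfies
\[
\int_\Omega G(Du)^s\dx\le C(n,\Gamma,s)\int_\Omega G^*(g)^s\dx .
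\]
\item[\rm(b)] Let $F(x,\xi)=a(x)G(\xi)$, with $a$ uniformly continuous and $1\le a\le\Gamma$. Every local minimizer $u$ satisfies, for $B_R\Subset\Omega$ with $R\le1$,
\[
\int_{B_{R/2}}G(Du)^s\dx\le C\int_{B_R}\Big(G^*(g)^s+\overline G\big(|u|/R\big)^s\Big)\dx,
\]
where $C$ depends on $n,\Gamma,s$ and the modulus of continuity of $a$.
\end{itemize}
\end{theorem}

The constant in (a) does not depend on $H$. Taking for $G$ a multiple of $|\xi|^p$, we see that the global form of \eqref{CZ} holds as soon as $F_{\xi\xi}\gtrsim|\xi|^{p-2}\mathbb I$, however fast $F$ grows. Taking $G=\sum_i|\xi_i|^{p_i}$, we get that $g_i\in L^{sp_i'}$ for all $i$ implies $u_{x_i}\in L^{sp_i}$ for all $i$, with arbitrary exponents $p_i>1$. Some integrability of $u$ has to be assumed in (b), because of the unbounded minimizer in \cite{Gia}.

At nearly linear growth (G2) fails. Here we suppose that $F(x,\cdot)\in C^2(\R^n)$ and
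\begin{gather}
\nu|\xi|\log(1+|\xi|)\le F(x,\xi)\le\Lambda\big(1+|\xi|\log(1+|\xi|)\big),\tag{L1}\\
\nu\frac{|\mu|^2}{1+|\xi|}\le\langle F_{\xi\xi}(x,\xi)\mu,\mu\rangle\le\Lambda|\mu|^2,\tag{L2}\\
|F_\xi(x,\xi)-F_\xi(y,\xi)|\le\omega(|x-y|)\log(\mathrm e+|\xi|),\tag{L3}
\end{gather}
where $\omega:[0,\infty)\to[0,\infty)$ is nondecreasing and $\omega(0+)=0$.

\begin{theorem}\label{LlogL}
Let $u$ be a local minimizer of \eqref{functional} under {\rm(L1)--(L3)}.
\begin{itemize}
\item[\rm(a)] If $\omega(r)\log(1/r)\to0$ as $r\to0$ and $g$ is continuous, then $Du\in L^s_{\loc}(\Omega)$ for all $s<\infty$.
\item[\rm(b)] If $\int_0^1\omega(r)\,{\rm d}r/r<\infty$ and $g=0$, then $u\in W^{1,\infty}_{\loc}(\Omega)$.
\end{itemize}
These conditions are sharp. The conclusion of {\rm(a)} can fail if $\omega(r)=O(1/\log(1/r))$ and $g=0$, and also if $\omega=0$ and $g$ is bounded. The conclusion of {\rm(b)} can fail for every concave $\omega$ for which the integral diverges.
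\end{theorem}

By the Orlicz--Sobolev embedding, \eqref{EP} implies (L3) with $\omega(r)\approx\log^{1-1/n-\sigma}(1/r)$, which is a Dini modulus once $\sigma>2-1/n$. Part (b) therefore contains the Lipschitz regularity proved in \cite{EP}, and it asks neither for a radial structure nor for derivatives in $x$.

Let us describe the proofs. The classical Lipschitz truncation \cite{AF} modifies a function where its gradient is large. The energy of the new piece is controlled only up to a large constant, so that one gains only a little integrability. We construct a truncation whose gradient is an \emph{average} of the original gradient. By Jensen's inequality it increases no convex energy, and the energy saved is bounded from below through (F2) alone. Using it as a competitor gives a level set inequality with an arbitrarily small constant, and no regularity theory for the homogeneous equation is involved.

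The truncation is obtained by subtracting the function from a linear one and rearranging the difference monotonically along lines. Monotone rearrangements and their P\'olya--Szeg\H o inequalities are classical \cite{K,Al}; their use as a Lipschitz truncation seems to be new. Cutting by affine functions in convex domains is familiar from the bounded slope condition \cite{St}, and the integration over levels follows \cite{AM07}. For Theorem \ref{LlogL}(b) we run a Moser iteration on finite differences, a device also used in \cite{DM25}, in which the exponent is tied to the step through $\omega$. All our arguments are scalar and variational. Systems and the equality cases in \eqref{gap} are not treated.

\section{Preliminaries and notations}

The letters $C$ and $c$ stand for positive constants that may change at each occurrence. Balls that appear in the same argument are concentric. We shall use the following standard lemma \cite[Lemma 6.1]{Giu}.

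\begin{lemma}\label{iter}
Let $\Psi:[R/2,R]\to[0,\infty)$ be bounded, let $P,Q,\theta\ge0$, and suppose that $\Psi(r_1)\le\frac12\Psi(r_2)+P+Q(r_2-r_1)^{-\theta}$ whenever $R/2\le r_1<r_2\le R$. Then $\Psi(R/2)\le C(\theta)(P+QR^{-\theta})$.
\end{lemma}

The next statement is a special case of the local boundedness theorem of Trudinger \cite{T}. It is needed only in Section \ref{secapp}.

\begin{lemma}\label{trud}
There is $s(n)<\infty$ with the following property. Let $z\in W^{1,2}(B_r)$ solve $\operatorname{div}(\mathbb ADz+b)=0$, where $\mathbb A(x)$ is symmetric and $0<\mathbb A\le\Lambda\mathbb I$. Then $\|z\|_{L^\infty(B_{r/2})}$ is bounded in terms of $n,r,\Lambda$ and the $L^{s(n)}(B_r)$ norms of $z$, $b$ and $\mathbb A^{-1}$.
\end{lemma}

\subsection{Some background material on convex bodies}

Let $K\subset\R^n$ be a compact convex set with nonempty interior and $K=-K$. We denote by $\|\cdot\|_K$ the norm with unit ball $K$, and by $\varrho$ the largest radius such that $B_\varrho(0)\subset K$. Auerbach's lemma gives a basis of vectors of $K$-norm one whose dual basis $b_1^*,\dots,b_n^*$ also has norm one. The $2n$ vectors $\pm nb_i^*$, which we call $e_1,\dots,e_{2n}$, satisfy
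\begin{equation}\label{auer}
\{\xi:\ \xi\cdot e_i\le1\ \text{for all }i\}\subset K,\qquad \xi\cdot e_i\le n\|\xi\|_K,\qquad |e_i|\le n/\varrho .
\end{equation}

Let $G$ be a Young function satisfying (G1), and $K=K_\lambda:=\{G\le\lambda\}$ with $\lambda>0$. Then $\overline G(\varrho)=\lambda$. By convexity $G(\xi)\ge\lambda\|\xi\|_K$ if $\|\xi\|_K\ge1$. Applying this to $4n\xi$ and using (G1), we find for every sufficiently large $A=A(n,\Gamma)$
\begin{equation}\label{gauge}
\lambda\Big(\|\xi\|_K-\frac1{4n}\Big)_+\le A\,G(\xi)\,\one_{\{G(\xi)>\lambda/A\}} .
\end{equation}

\subsection{Some elementary inequalities}

We write
\[
\ell_{x,\zeta}(\xi)=F(x,\zeta)+F_\xi(x,\zeta)\cdot(\xi-\zeta)
\]
for the tangent plane of $F(x,\cdot)$ at $\zeta$. If $F=aG$ is not differentiable, $F_\xi$ means $aG'$, where $G'$ is a Borel selection of the subdifferential with $G'(0)=0$. In all cases $\ell_{x,0}=0$. Outside Sections \ref{secapriori} and \ref{secapp}, ellipticity enters only through the inequality
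\begin{equation}\label{E}
F(x,\xi)\ge\ell_{x,\zeta}(\xi)+\nu_0\,G(\xi)\,\one_{\{G(\xi)>A\lambda\}}\qquad\text{for }\zeta\in K_\lambda,\ \xi\in\R^n .
\end{equation}

\begin{lemma}\label{lemE}
Inequality \eqref{E} holds, with $\nu_0>0$ and $A\ge1$ depending only on the structural constants, in the following cases:
\begin{itemize}
\item[\rm(i)] $F$ satisfies {\rm(F2)} for some $p\ge1$, $G=|\xi|^p$ and $\lambda\ge1$;
\item[\rm(ii)] $F=aG$ with $a\ge1$, $G$ satisfies {\rm(G1)} and {\rm(G2)}, and $\lambda>0$.
\end{itemize}
In case {\rm(ii)} the tangent planes $\ell^G_\zeta$ of $G$ at the points $\zeta\in K=K_\lambda$ satisfy
\begin{equation}\label{plane}
|\ell^G_\zeta(\xi)|\le2\Gamma\lambda(1+\|\xi\|_K)\le4\Gamma(\lambda+G(\xi)).
\end{equation}
\end{lemma}

\begin{proof}
(i) Take $A=4^p$. If $|\xi|^p>A\lambda$ and $\frac12\le t\le1$, then $1<\frac38|\xi|\le|\zeta+t(\xi-\zeta)|\le|\xi|$, and $|\xi-\zeta|\ge\frac34|\xi|$. Integrate (F2) twice along this half of the segment from $\zeta$ to $\xi$, and use convexity on the other half.

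(ii) For $\xi\in K$ we have $G'(\zeta)\cdot\xi\le G(\zeta+\xi)\le\Gamma\lambda$. Hence $|G'(\zeta)\cdot\xi|\le\Gamma\lambda\|\xi\|_K$ for all $\xi$, which gives \eqref{plane}. Fix an integer $j$ with $2^j\ge8\Gamma$. If $\|\xi\|_K\ge\Gamma^j$, then
\[
G(\xi)\ge(2\Gamma)^jG(\Gamma^{-j}\xi)\ge2^j\lambda\|\xi\|_K\ge2\ell^G_\zeta(\xi).
\]
By (G1), the inequality $G(\xi)>A\lambda$ forces $\|\xi\|_K\ge\Gamma^j$ when $A$ is large. So \eqref{E} holds with $\nu_0=\frac12$.
\end{proof}

From now on $A$ is so large that both \eqref{gauge} and \eqref{E} hold.

\section{A truncation result}

\begin{proposition}\label{trunc}
Let $K$ and $\varrho$ be as in Section 2.1, let $w\in W^{1,1}(\R^n)$ have compact support, and set
\[
\mathcal E=\int_{\R^n}\Big(\|Dw\|_K-\frac1{2n}\Big)_+\dx .
\]
\begin{itemize}
\item[\rm(a)] If $w$ is bounded, there are a compactly supported Lipschitz function $v$ with $Dv\in K$ a.e., and a measure $\gamma\ge0$ on $\R^n\times\R^n$ whose two marginals are the Lebesgue measure, such that
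\begin{gather}
\iint\phi(x)\cdot Dw(y)\dg(x,y)=\int\phi\cdot Dv\dx\quad\text{for all bounded Borel fields }\phi,\label{T1}\\
|\{v\ne w\}|+\gamma(\{x\ne y\})\le C(n)\,\mathcal E,\label{T2}\\
|v-w|\le\Theta\ \text{ a.e.},\qquad |x-y|\le\Theta/\varrho\ \ \gamma\text{-a.e.},\label{T3}
\end{gather}
where $\Theta=C(n)\|w\|_\infty$. If $w\in W^{1,p}(\R^n)$ with $p>n$, one can take instead $\Theta=C(n,p)\|Dw\|_p^{p/n}\varrho^{1-p/n}$.
\item[\rm(b)] If $\Omega$ is convex and $w\in W^{1,1}_0(\Omega)$, there is $v\in W^{1,1}_0(\Omega)$ with $Dv\in K$ a.e.\ and $|\{v\ne w\}|\le C(n)\mathcal E$, such that
\begin{equation}\label{T4}
\int_\Omega\Phi(Dv)\dx\le\int_\Omega\Phi(Dw)\dx\quad\text{for all convex Lipschitz }\Phi:\R^n\to\R .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
In Steps 1--3 we assume that $w$ is continuous and piecewise affine, with finitely many pieces.

\emph{Step 1: one direction.} Let $e\ne0$. We modify $w$ so as to obtain $Dw\cdot e\le1$. After a linear change of variables, $e$ is the first coordinate vector, and we write $x=(x_1,x')$. Choose $\kappa\in(\frac34,1]$ different from the finitely many values of $\partial_1w$, and set
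\[
V=x_1-\frac w\kappa,\qquad Z(t,x')=t+\int_\R\big(\one_{\{V(x_1,x')<t\}}-\one_{\{x_1<t\}}\big)\,{\rm d}x_1 .
\]
Each $V(\cdot,x')$ has finite level sets, so $Z$ is continuous. Projecting the faces of the graph of $V$ along $e$, we divide the $(t,x')$-space into finitely many polyhedral cells. In the interior of a cell, the solutions of $V(\cdot,x')=t$ are affine functions $y_1<\dots<y_{2N+1}$ of $(t,x')$. Since $V=x_1$ for large $|x_1|$, the sign of $\partial_1V$ at $P_i=(y_i,x')$ is $(-1)^{i+1}$, and
\[
Z=y_1-y_2+\dots+y_{2N+1}\in[y_1,y_{2N+1}].
\]
Differentiating the identities $V(y_i,x')=t$, we get
\begin{equation}\label{DZ}
\partial_tZ=\sum_i\frac1{|\partial_1V(P_i)|},\qquad (1,-D_{x'}Z)=\sum_i\frac{DV(P_i)}{|\partial_1V(P_i)|}.
\end{equation}
In particular $Z(\cdot,x')$ is strictly increasing. Its inverse $V^*(\cdot,x')$ is the increasing rearrangement of $V(\cdot,x')$. The function $w^*=\kappa(x_1-V^*)$ is continuous, piecewise affine and compactly supported, and $\partial_1w^*\le1$.

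Put $\theta_i=(|\partial_1V(P_i)|\,\partial_tZ)^{-1}$. By \eqref{DZ},
\[
\sum_i\theta_i=1,\qquad Dw^*(Z,x')=\sum_i\theta_i\,Dw(P_i).
\]
The map $\mathcal T(y)=(Z(V(y),y'),y')$ sends each $P_i$ to $(Z,x')$, and its Jacobian at $P_i$ has modulus $1/\theta_i$. By the area formula, $\mathcal T$ preserves the Lebesgue measure and
\begin{equation}\label{cond}
\int\phi(\mathcal Ty)\cdot Dw(y)\,{\rm d}y=\int\phi\cdot Dw^*\dx
\end{equation}
for all bounded Borel fields $\phi$. Moreover, Jensen's inequality gives
\begin{equation}\label{jensen}
\int\Phi(Dw^*)\dx\le\int\Phi(Dw)\dx\qquad\text{for every convex }\Phi\text{ with }\Phi(0)=0 .
\end{equation}

We next estimate the set where something has changed. On a fixed line $x'=\text{const}$, let $J$ be the set of values that $V$ takes more than once, and $E=V^{-1}(J)$. Outside $E$ we have $\mathcal Ty=y$ and $w^*=w$. Almost every $t\in J$ is taken at some point where $\partial_1V<0$, and the signs of $\partial_1V$ on a level set add up to $1$. Therefore, with one-dimensional integrals,
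\[
\kappa|E|-\int_E\partial_1w=\kappa\int_E\partial_1V=\kappa|J|\le\kappa\int(\partial_1V)_-=\int(\partial_1w-\kappa)_+ .
\]
Since $\int_E\partial_1w\le\frac12|E|+\int(\partial_1w-\frac12)_+$, an integration in $x'$ yields
\begin{equation}\label{moved}
|\{w^*\ne w\}\cup\{\mathcal T\ne{\rm id}\}|\le8\int\big(Dw\cdot e-\tfrac12\big)_+\dx .
\end{equation}
Formulas \eqref{cond}--\eqref{moved} are invariant under linear changes of variables, so they hold in the original coordinates.

Finally, $|y_i-t|\le\|w\|_\infty/\kappa$ for all $i$, hence $|Z-t|\le\|w\|_\infty/\kappa$ and $\|w^*\|_\infty\le\|w\|_\infty$. Let $\Theta_e$ be the supremum of the numbers $\tau\ge0$ such that $w(y+\tau e)-w(y)\ge\frac34\tau$ for some $y$. Then $y_{2N+1}-y_1\le\Theta_e$, and so
\begin{equation}\label{displ}
|\mathcal Ty-y|\le\Theta_e|e|,\qquad|w^*(\mathcal Ty)-w(y)|\le\Theta_e .
\end{equation}
Clearly $\Theta_e\le3\|w\|_\infty$. If $p>n$, Morrey's inequality gives $\Theta_e\le C\|Dw\|_p(\Theta_e|e|)^{1-n/p}$, that is, $\Theta_e\le C\|Dw\|_p^{p/n}|e|^{p/n-1}$. By \eqref{displ} and Morrey's inequality again, $\|w^*-w\|_\infty$ obeys the same bound.

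\emph{Step 2: all directions.} Apply Step 1 successively with the vectors $e_1,\dots,e_{2n}$ of \eqref{auer}. Call $v$ the last function and $\mathcal T$ the composition of the $2n$ maps. By \eqref{jensen} with $\Phi=(\xi\cdot e_i-1)_+$, a constraint that has been achieved is preserved at all later stages. Hence $Dv\in K$. By \eqref{jensen} again, neither $\|Dw\|_p$ nor the right-hand sides of \eqref{moved} increase along the procedure. Identity \eqref{cond} is stable under composition. Taking for $\gamma$ the image of the Lebesgue measure under $y\mapsto(\mathcal Ty,y)$, and using \eqref{auer}, we obtain \eqref{T1}--\eqref{T3}.

\emph{Step 3: convex domains.} Suppose that $w$ is supported in a convex polytope $\Pi\subset\Omega$. In the coordinates of Step 1, the nonempty sections of $\Pi$ are intervals $[a(x'),b(x')]$, where $a=\max_ja_j$ and $b=\min_jb_j$ for finitely many affine functions $a_j,b_j$. Before rearranging, we replace $w$ in $\Pi$ by $\min\{w,l\}$ for each $l=\frac34(x_1-a_j)$, and then by $\max\{w,l\}$ for each $l=\frac34(x_1-b_j)$. Each operation keeps the boundary values zero. On the set where it acts, the mean value of $Dw$ is $Dl$, so it satisfies \eqref{jensen}.

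If $x_1\in[a,b]$ and $w(x_1,x')>\frac34(x_1-a)$, then $x_1-a\le4\int_\R(\partial_1w-\frac12)_+$. The same holds at the other end. Thus the modified set obeys the bound in \eqref{moved}. After these operations $V(\cdot,x')$ maps $[a,b]$ into itself and is the identity elsewhere, so $w^*$ is supported in $\Pi$. Doing this at each stage of Step 2 proves (b) for piecewise affine $w$.

\emph{Step 4: passage to the limit.} Choose piecewise affine $w_j\to w$ in $W^{1,1}$ and a.e. In case (a) we take them supported in a fixed ball, with $\|w_j\|_\infty\le\|w\|_\infty$, and converging in $W^{1,p}$ for the last assertion. In case (b) we take them compactly supported in $\Omega$. The corresponding $v_j$ are equi-Lipschitz and have equibounded supports. Along a subsequence $v_j\to v$ uniformly, $Dv\in K$, and $|\{v\ne w\}|\le\liminf|\{v_j\ne w_j\}|$. Lower semicontinuity gives \eqref{T4}.

In case (a) the measures $\gamma_j$ coincide outside a fixed compact set, so a subsequence converges weakly to a measure $\gamma$ with Lebesgue marginals. The bounds on $\gamma$ in \eqref{T2} and \eqref{T3} concern open sets and pass to the limit. For continuous $\phi$ so does \eqref{T1}: since the second marginals are fixed, we may replace $Dw_j$ and $Dw$ by one continuous field, at the price of their $L^1$ distance from it. Both sides of \eqref{T1} are finite measures acting on $\phi$, so the identity extends to bounded Borel fields.
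\end{proof}

\section{A Caccioppoli type inequality}\label{seccac}

In this section $G$ is a Young function satisfying (G1), and $u$ is a local minimizer of \eqref{functional} with $G(Du)\in L^1_{\loc}(\Omega)$. The last property follows from \eqref{E} with $\zeta=0$.

Fix $B_R\Subset\Omega$ with $R\le1$, radii $R/2\le r_1<r_2\le R$, and put $d=r_2-r_1$. Take cut-off functions $\eta_0\in C^1_0(B_{r_1+d/2})$ and $\chi\in C^1_0(B_{r_2})$, equal to $1$ on $B_{r_1}$ and on $B_{r_1+d/2}$ respectively, with values in $[0,1]$ and gradients bounded by $4/d$. Let $\eta=\eta_0^q$, where $q>1$ is specified in each application. Products with $\eta$ are understood to vanish where $\eta=0$. Given $\lambda,T>0$, we apply Proposition \ref{trunc}(a) to
\[
w=\chi\max\{-T,\min\{u,T\}\},\qquad K=K_\lambda,
\]
and obtain $v$, $\gamma$ and $\Theta$.

\begin{lemma}\label{cac}
Assume \eqref{E} at the level $\lambda$. Let $0<\eps<1$ and $0\le f\in L^1(B_R)$, and suppose that for all $\zeta\in K_\lambda$ and $\xi\in\R^n$:
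\begin{itemize}
\item[\rm(A1)] $16nT\le d\varrho$, and $f>\lambda$ a.e.\ on $B_R\cap\{|u|>T\}$;
\item[\rm(A2)] $|\eta(x)\ell_{x,\zeta}(\xi)-\eta(y)\ell_{y,\zeta}(\xi)|\le\eps(\lambda+G(\xi))$ whenever $|x-y|\le\Theta/\varrho$;
\item[\rm(A3)] a.e.\ on $\{\eta>0\}$, if $z=tD\eta$ with $|t|\le\Theta+|u|\one_{\{|u|>T\}}$, then
\[
\eta\big[F(x,\zeta+z/\eta)-F(x,\zeta)\big]+G(z)\le\eps(\lambda+f);
\]
\item[\rm(A4)] $|g\cdot\xi|\le\eps(G(\xi)+f)$ a.e.\ in $B_R$.
\end{itemize}
Then, with $C=C(n,\Gamma,\nu_0,A)$,
\begin{equation}\label{level}
\int_{B_{r_1}\cap\{G(Du)>A\lambda\}}G(Du)\dx\le C\eps\int_{B_{r_2}\cap\{G(Du)>\lambda/A\}}G(Du)\dx+C\eps\int_{B_R\cap\{f>\lambda\}}f\dx .
\end{equation}
\end{lemma}

\begin{proof}
Denote the three integrals in \eqref{level} by $I_0$, $I_1$ and $I_2$. By (A1), $T\|D\chi\|_K\le1/(4n)$. Hence
\[
\|Dw\|_K\le\|Du\|_K\one_{B_{r_2}}+\frac1{4n},\qquad G(Dw)\le\Gamma\big(G(Du)\one_{B_{r_2}}+\lambda\big).
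\]
From \eqref{T2} and \eqref{gauge} we deduce
\begin{equation}\label{small}
\lambda|\{v\ne w\}|+\lambda\gamma(\{x\ne y\})\le CI_1,\qquad\iint_{\{x\ne y\}}G(Dw(y))\dg\le CI_1 .
\end{equation}
For the second bound we split according to whether $G(Du(y))\le\lambda$ or not.

We first estimate the energy saved by the truncation. By \eqref{T1} with $\phi=\eta F_\xi(x,Dv)$,
\[
\int\eta F(x,Dv)\dx=\iint\eta(x)\,\ell_{x,Dv(x)}(Dw(y))\dg .
\]
On the other hand, \eqref{E} at the point $y$ with $\zeta=Dv(x)$ gives
\[
\int\eta F(y,Dw)\,{\rm d}y\ge\iint\eta(y)\,\ell_{y,Dv(x)}(Dw(y))\dg+\nu_0\int_{\{G(Dw)>A\lambda\}}\eta\,G(Dw)\,{\rm d}y .
\]
The integrands of the two double integrals agree on the diagonal. By \eqref{T3}, (A2) and \eqref{small}, the integrals differ by at most $C\eps I_1$. On $\{\eta>0\}$ we have $Dw=Du\,\one_{\{|u|\le T\}}$. Using \eqref{E} with $\zeta=0$ on $\{|u|>T\}$, we conclude that
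\begin{equation}\label{saved}
\nu_0I_0\le\int\eta\big[F(x,Du)-F(x,Dv)\big]\dx+C\eps I_1 .
\end{equation}

Now we compare $u$ with $\tilde u=u+\eta(v-u)$. Let $z=(v-u)D\eta$ and $E=\{\eta>0\}\cap\{v\ne u\}$. By convexity,
\[
F(x,D\tilde u)\le(1-\eta)F(x,Du)+\eta F(x,Dv+z/\eta).
\]
By \eqref{T3}, assumption (A3) applies to $z$; in particular $\tilde u$ has finite energy. Almost everywhere outside $E$ we have $z=0$ and $\eta(Du-Dv)=0$. Minimality, (A3) and (A4) then give
\begin{align*}
\int\eta\big[F(x,Du)-F(x,Dv)\big]\dx&\le\int_E\Big(\eps(\lambda+f)+g\cdot\big(\eta(Du-Dv)-z\big)\Big)\dx\\
&\le C\eps\int_E\big(\lambda+G(Du)+f\big)\dx\le C\eps\big(\lambda|E|+I_1+I_2\big).
\end{align*}
Since $E\subset\{v\ne w\}\cup(B_R\cap\{|u|>T\})$, we have $\lambda|E|\le CI_1+I_2$ by \eqref{small} and (A1). Together with \eqref{saved}, this proves \eqref{level}.
\end{proof}

\begin{lemma}\label{integ}
Given $1<s<\infty$, there is $\eps=\eps(n,\Gamma,\nu_0,A,s)\in(0,1)$ with the following property. Let $P,Q,\theta\ge0$. Suppose that for every pair $r_1<r_2$ there are $f$ and $\lambda_0\ge0$ such that \eqref{level} holds for all $\lambda>\lambda_0$, and
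\[
\int_{B_R}\big(f^s+\lambda_0^{s-1}G(Du)\big)\dx\le P+Qd^{-\theta}.
\]
Then $\int_{B_{R/2}}G(Du)^s\dx\le C(P+QR^{-\theta})$, with $C=C(n,\Gamma,\nu_0,A,s,\theta)$.
\end{lemma}

\begin{proof}
For $N>0$, the function $\Psi(r)=\int_{B_r}G(Du)\min\{G(Du),N\}^{s-1}\dx$ is bounded on $[R/2,R]$. Multiply \eqref{level} by $(s-1)\lambda^{s-2}$ and integrate over $(\lambda_0,N)$. By Fubini's theorem,
\[
A^{1-s}\Psi(r_1)\le C\eps A^{s-1}\Psi(r_2)+C\int_{B_R}f^s\dx+\lambda_0^{s-1}\int_{B_R}G(Du)\dx .
\]
This is trivially true also when $N\le\lambda_0$. Choose $\eps$ with $C\eps A^{2s-2}\le\frac12$, apply Lemma \ref{iter}, and let $N\to\infty$.
\end{proof}

\section{The Calder\'on--Zygmund estimates}

In the local estimates below, $\eps$ is the number given by Lemma \ref{integ}.

\subsection{Proof of Theorem \ref{main}}

Take $G=|\xi|^p$ and $\lambda=k^p$ with $k\ge1$, so that $\varrho=k$. Inequality \eqref{E} holds by Lemma \ref{lemE}(i), and (A4) holds as soon as $f\ge|g/\eps|^{p'}$. Let $|\zeta|\le k$. For $|x-y|\le h\le1$, assumptions (F1), (F3) and $F(x,0)=0$ give
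\begin{equation}\label{A2pq}
|\eta(x)\ell_{x,\zeta}(\xi)-\eta(y)\ell_{y,\zeta}(\xi)|\le C\Big(\frac hd+h^\alpha\Big)k^{q-1}(k+|\xi|)\le\frac{Ch^\alpha k^{q-p}}d\,(k^p+|\xi|^p).
\end{equation}
If $z=tD\eta$ and $b=|t|/d$, then $|z|\le Cb\,\eta^{1-1/q}$. Hence (F1) yields
\begin{equation}\label{A3pq}
\eta\big[F(x,\zeta+z/\eta)-F(x,\zeta)\big]+|z|^p\le C|z|\Big(k+\frac{|z|}\eta\Big)^{q-1}+Cb^p\le C\big(k^{q-1}b+b^q\big).
\end{equation}

\emph{The case $q<p+\alpha$.} Here $0<\beta\le1$. We prove \eqref{estmain}, assuming that its right-hand side is finite. For a small $\tau\in(0,d)$ we set
\[
T=\tau k^\beta,\qquad f=|g/\eps|^{p'}+(|u|/\tau)^{p/\beta},
\]
and we may take $\Theta=C(n)T$. Condition (A1) holds if $16n\tau\le d$. With $h=\Theta/k$ we have $h^\alpha k^{q-p}=C\tau^\alpha$. By \eqref{A2pq}, (A2) holds if $C\tau^\alpha\le\eps d$.

To check (A3), let $\bar k=(\lambda+f)^{1/p}\ge k$. Then $b\le C(\tau/d)\bar k^\beta$. Since $\alpha\le1$, we have $q\beta\le q-1+\beta\le p$. So the right-hand side of \eqref{A3pq} is at most $C(\tau/d)\bar k^p$, and (A3) holds if $C\tau\le\eps d$.

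All these requirements are met by $\tau=c\,d^{1/\alpha}$, with $c$ depending only on the structural constants and on $s$. Lemma \ref{integ} with $\lambda_0=1$ now gives \eqref{estmain}. This settles the case of bounded minimizers.

\emph{The case $q/p<1+\alpha/n$ and $p\le n$.} Then $q<p+\alpha$, so \eqref{estmain} is available for every exponent in $(1,s]$. If $p=n$, then $u$ is locally integrable to every power and we are done. If $p<n$, the number $\vartheta=\beta n/(n-p)$ is larger than $1$. Suppose that $Du\in L^m_{\loc}$ for some $m\ge p$. By the Sobolev embedding $u\in L^{mn/(n-p)}_{\loc}$, and \eqref{estmain} gives $Du\in L^{\min\{\vartheta m,\,sp\}}_{\loc}$. Starting from $m=p$, we reach $sp$ in finitely many steps.

\emph{The case $q/p<1+\alpha/n$ and $p>n$.} Here the constants may depend on $u$ and $R$. Take $T=1+\sup_{B_R}|u|$ and $f=|g/\eps|^{p'}$. Since $\|Dw\|_p\le C/d$, the last assertion of Proposition \ref{trunc}(a) allows us to take $\Theta=Cd^{-p/n}k^{1-p/n}$. With $h=\Theta/k$ and $b\le\Theta/d$ we get
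\[
h^\alpha k^{q-p}\le Cd^{-\alpha p/n}k^{q-p-\alpha p/n},\qquad k^{q-1-p}\,b\le Cd^{-1-p/n}k^{q-p-p/n}.
\]
In both bounds the exponent of $k$ is negative, as it is in $\Theta$. By \eqref{A2pq} and \eqref{A3pq}, conditions (A1)--(A3) hold for all $\lambda>\lambda_0:=Cd^{-N}$, if $C$ and $N$ are large enough. Lemma \ref{integ} concludes the proof. \qed

\subsection{Proof of Theorem \ref{nogap}}

Condition (G2) gives $G^*(2g)\le2\Gamma G^*(g)$. Hence
\begin{equation}\label{young}
|g\cdot\xi|\le\eps\big(G(\xi)+G^*(g/\eps)\big),\qquad G^*(g/\eps)\le C(\Gamma,\eps)\,G^*(g).
\end{equation}

(a) Comparison with $0$ shows that $F(Du)\in L^1(\Omega)$. For $\lambda>0$, let $F_\lambda$ be the supremum over $\zeta\in K_\lambda$ of the planes $\ell^G_\zeta+\ell^H_\zeta$, where $\ell^H_\zeta$ is a tangent plane of $H$ at $\zeta$. The function $F_\lambda$ is convex and Lipschitz, and it equals $F$ on $K_\lambda$. Since $\ell^H_\zeta\le H$, the proof of Lemma \ref{lemE}(ii) gives
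\[
F-F_\lambda\ge\tfrac12\,G\,\one_{\{G>A\lambda\}} .
\]
Apply Proposition \ref{trunc}(b) to $w=u$ and $K=K_\lambda$, and let $E=\{v\ne u\}$ and $f=G^*(g/\eps)$. By \eqref{T4}, $\int_\Omega F(Dv)\dx=\int_\Omega F_\lambda(Dv)\dx\le\int_\Omega F_\lambda(Du)\dx$. Using minimality, \eqref{young} and \eqref{gauge}, we find
\begin{align*}
\frac12\int_{\{G(Du)>A\lambda\}}G(Du)\dx&\le\int_\Omega\big(F(Du)-F(Dv)\big)\dx\le\int_Eg\cdot(Du-Dv)\dx\\
&\le\eps\int_E\big(G(Du)+\lambda+2f\big)\dx\\
&\le C\eps\int_{\{G(Du)>\lambda/A\}}G(Du)\dx+2\eps\int_{\{f>\lambda\}}f\dx,
\end{align*}
with $C=C(n,\Gamma)$. Multiply by $\lambda^{s-2}$ and integrate over $(0,N)$, as in Lemma \ref{integ}. For small $\eps=\eps(n,\Gamma,s)$ the first term on the right, which is finite, can be absorbed. Letting $N\to\infty$ gives the estimate.

(b) We may assume that the right-hand side is finite. Let $q=\log_2\Gamma$, so that $G(t\xi)\le\Gamma t^qG(\xi)$ for $t\ge1$. For $\lambda>0$ set
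\[
\tau=cd,\qquad T=\tau\varrho,\qquad\Theta=C(n)T,\qquad f=G^*(g/\eps)+\overline G(|u|/\tau),
\]
with $c$ small. Then \eqref{E}, (A1) and (A4) hold. If $|x-y|\le\Theta/\varrho=C(n)cd$, the difference $|\eta(x)a(x)-\eta(y)a(y)|$ tends to $0$ with $c$, uniformly in $d$. By \eqref{plane}, (A2) holds for small $c$.

For $\zeta\in K_\lambda$ and $0<\vartheta<1$, convexity and (G1) give
\[
G(\zeta+\xi)-G(\zeta)\le\vartheta\,G(\zeta+\xi/\vartheta)\le\Gamma\vartheta\lambda+C(\vartheta)G(\xi).
\]
Since $z/\eta=qtD\eta_0/\eta_0$ and $\eta=\eta_0^q$, the left-hand side in (A3) is at most $\Gamma^2\vartheta\lambda+C(\vartheta)\overline G(|t|/d)$. Moreover $|t|/d\le c\,(C(n)\varrho+|u|/\tau)$, so $\overline G(|t|/d)\le Cc\,(\lambda+f)$. Choosing first $\vartheta$ and then $c$, we get (A3). Finally $f\le CG^*(g)+C(R/d)^q\,\overline G(|u|/R)$, and Lemma \ref{integ} with $\lambda_0=0$ gives the result. \qed

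\subsection{Proof of Theorem \ref{LlogL}(a)}

By (L1) and convexity,
\begin{equation}\label{flux}
|F_\xi(x,\xi)|\le C\log(\mathrm e+|\xi|),\qquad F_\xi(x,\xi)\cdot\xi\ge\nu|\xi|\log(1+|\xi|).
\end{equation}
Fix $\beta\in(1-\frac1n,1)$. Then (F1) and (F2) hold with $p=1$ and $q=2-\beta$. Take $G=|\xi|$ and $\lambda=\varrho=k\ge1$. Subtracting a constant vector from $g$ does not change the local minimizers. On small balls $B_R$ we may therefore assume $|g|\le\eps$, which gives (A4). Set
\[
\tau=cd,\qquad T=\tau k^\beta,\qquad\Theta=C(n)T,\qquad f=(|u|/\tau)^{1/\beta}.
\]
Since $q-1+\beta=1$, conditions (A1) and (A3) follow for small $c$ exactly as in the proof of Theorem \ref{main}. With $h=\Theta/k=C(n)\tau k^{\beta-1}$, the left-hand side in (A2) is at most
\[
C\Big(\frac hd+\omega(h)\Big)\log(\mathrm e+k)\,(k+|\xi|)\le C\Big(c+\omega(h)\log\frac1h\Big)(k+|\xi|).
\]
As $h\le C(n)c$, (A2) holds for small $c$.

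By Lemma \ref{integ}, $u\in L^{s/\beta}_{\loc}$ implies $Du\in L^s_{\loc}$, for every $s>1$. Hence $Du\in L^m_{\loc}$ implies $Du\in L^{m\beta n/(n-1)}_{\loc}$ for every $m\ge1$. Since $\beta n/(n-1)>1$, the claim follows by iteration. \qed

\section{The a priori estimate}\label{secapriori}

We turn to Theorem \ref{LlogL}(b). In this section and the next, $g=0$ and $\omega$ satisfies the Dini condition. Note that
\begin{equation}\label{dinilog}
\omega(r)\log\frac1r\le2\int_r^{\sqrt r}\omega(t)\,\frac{{\rm d}t}t\to0\qquad\text{as }r\to0 .
\end{equation}

\begin{proposition}\label{apriori}
Assume {\rm(L1)--(L3)}. Let $u\in W^{1,\infty}(B_R)$, $R\le1$, be a local minimizer with $\|u\|_{L^\infty(B_R)}+\|Du\|_{L^1(B_R)}\le S$, where $S\ge1$. Then $\|Du\|_{L^\infty(B_{R/2})}\le C(n,\nu,\Lambda,\omega,R,S)$.
\end{proposition}

\begin{proof}
Increasing $\omega$, we may assume $\omega(r)\ge r^{1/4}$. Let $r_1,r_2,d$ be as in Section \ref{seccac}, and now take $\eta=\eta_0$. Put $M=\|Du\|_{L^\infty(B_{r_2})}$. By Lemma \ref{iter}, it suffices to find $M_0=M_0(n,\nu,\Lambda,\omega,R,S)$ such that
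\begin{equation}\label{goal}
M\ge M_0d^{-8}\quad\Longrightarrow\quad\|Du\|_{L^\infty(B_{r_1})}\le M/2 .
\end{equation}
Assume $M\ge M_0d^{-8}$. Below, $C$ and $c$ depend only on $n,\nu,\Lambda$, integrals are over $B_R$, and $M_0$ is increased when necessary. Set
\[
L=\log M,\qquad m=M^{3/4},\qquad\delta=\delta(h)=\omega(h)L\quad\text{for }0<h\le1/m .
\]
By \eqref{dinilog}, $\delta$ is as small as we wish. Moreover $h\le d/8$ and
\begin{equation}\label{cut}
hM\|D\eta\|_\infty\le4h^{1/2}M^{5/8}/d\le h^{1/2}m\le\delta^2m/L^2 .
\end{equation}
For $|e|\le1$ let $u_e=u(\cdot+he)$, and define
\[
W_{e,\pm}=\max\Big\{m,\ \pm\eta\,\frac{u_e-u}h\Big\},\qquad V_e=m+\eta\big(|Du|+|Du_e|\big).
\]
These functions equal $m$ outside the support of $\eta$. For $s\ge3$ consider the finite quantities
\[
X_s(h)=\sup_{e,\pm}\|W_{e,\pm}\|_{L^s(B_R)},\qquad Y=\sup_{e,\pm,e'}\int W_{e,\pm}^{s-1}\,V_{e'}\dx .
\]

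\emph{Step 1: an estimate for $DW$.} Fix $W=W_{e,\pm}$. The field $\Delta=F_\xi(x+he,Du_e)-F_\xi(x,Du)$ is divergence free near the support of $\eta$. Testing with $W^s-m^s$ gives
\[
\int_{\{W>m\}}W^{s-1}\,\Delta\cdot\big(\eta(Du_e-Du)+(u_e-u)D\eta\big)\dx=0 .
\]
Let $U=\eta|Du_e-Du|$. By (L2), (L3) and Young's inequality,
\[
\eta\,\Delta\cdot(Du_e-Du)\ge\nu\frac{U^2}{V_e}-C\delta U\ge\frac\nu2\frac{U^2}{V_e}-C\delta^2V_e .
\]
By \eqref{flux} and \eqref{cut}, $|\Delta|\,|u_e-u|\,|D\eta|\le C\delta^2V_e$. Also $h|DW|\le(U+\delta m)\one_{\{W>m\}}$. Therefore
\begin{equation}\label{S1}
h^2\int W^{s-1}\frac{|DW|^2}{V_e}\dx\le C\delta^2Y .
\end{equation}

\emph{Step 2: an estimate for $Y$.} Let $\bar u$ be a standard mollification of $u$ at scale $h$. Fix $|e'|\le1$, and let $\widehat W$ be the sum of $W_{e',+}$, $W_{e',-}$ and the mean of the functions $W_{\tilde e,\pm}$ over $\tilde e\in B_1(0)$ and both signs. Then
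\[
\eta|D\bar u|+\eta|u_{e'}-\bar u|/h\le C\widehat W .
\]
We test the equation satisfied by $u_{e'}$ with $(W^{s-1}-m^{s-1})\,\eta\,(u_{e'}-\bar u)$. For $|\xi|\le M$, \eqref{flux} gives $|F_\xi|\le CL$ and $F_\xi\cdot\xi\ge cL(|\xi|-m)$. Dividing by $L$ and using \eqref{cut}, we get
\[
\int W^{s-1}\eta|Du_{e'}|\dx\le Sm^{s-1}+C\int W^{s-1}\widehat W\dx+Csh\int W^{s-2}|DW|\,\widehat W\dx .
\]
The first two terms on the right are at most $CX_s(h)^s$, since $S\le m|B_R|$. The H\"older and Minkowski inequalities for the measure $V_e\dx$ give $\int W^{s-3}\widehat W^2V_e\dx\le9Y$. By \eqref{S1} and the Cauchy--Schwarz inequality, the last term is then at most $Cs\delta Y$. The choice $e'=0$ is allowed, so $Y\le CX_s(h)^s+Cs\delta Y$.

Consequently there is $c_0=c_0(n,\nu,\Lambda)>0$ such that $Y\le CX_s(h)^s$ if $3\le s\le c_0/\delta$. Using \eqref{S1} once more, and decreasing $c_0$, we obtain for such $s$
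\begin{equation}\label{S2}
h\int|D(W^s)|\dx\le Cs\delta\,X_s(h)^s\le\tfrac12X_s(h)^s .
\end{equation}

\emph{Step 3: changing the step and the exponent.} Let $2h\le1/m$, and let $\widetilde W$ be defined as $W$ with $2h$ in place of $h$. A difference quotient of step $2h$ is the mean of two consecutive quotients of step $h$. By \eqref{cut} it follows that $\min\{W(x),W(x+he)\}\le(1+\delta)\widetilde W(x)$, and hence
\[
W(x)^s\le(1+\delta)^s\,\widetilde W(x)^s+|W(x+he)^s-W(x)^s| .
\]
Integrating and using \eqref{S2}, we find $(1-Cs\delta)X_s(h)^s\le(1+\delta)^sX_s(2h)^s$ with $Cs\delta\le\frac12$. Thus
\begin{equation}\label{S3}
X_s(h)\le \mathrm e^{C\delta(h)}X_s(2h)\qquad\text{for }3\le s\le c_0/\delta(h).
\end{equation}
Next, \eqref{S2} and the Sobolev inequality in $W^{1,1}(B_R)$ give $X_{sn/(n-1)}(h)\le h^{-2/s}X_s(h)$. Here one factor $1/h$ absorbs the Sobolev constant. Interpolating and iterating,
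\begin{equation}\label{S4}
X_t(h)\le h^{-2n(1/s-1/t)}X_s(h)\qquad\text{for }3\le s\le t\le c_0/\delta(h).
\end{equation}

\emph{Step 4: the iteration.} Let $h_j=2^{-j}/m$, $\delta_j=\delta(h_j)$ and $s_j=c_0/\delta_j$. Then $3\le s_j\nearrow\infty$. By \eqref{S3} and \eqref{S4} with $h=h_{j+1}$,
\[
\log X_{s_{j+1}}(h_{j+1})-\log X_{s_j}(h_j)\le C\delta_{j+1}+C(\delta_j-\delta_{j+1})(L+j).
\]
After a summation by parts, the sum of the right-hand sides is at most
\[
C\Big(L\delta_0+\sum_{j\ge0}\delta_j\Big)=CL\Big(\delta_0+\sum_{j\ge0}\omega(2^{-j}/m)\Big)\le\frac L8 .
\]
The last inequality holds for large $M_0$, by \eqref{dinilog} and the Dini condition. Since $X_{s_0}(h_0)\le CSm$, we get $X_{s_j}(h_j)\le CSM^{7/8}$ for all $j$. Letting $j\to\infty$ yields $\|\eta Du\|_\infty\le CSM^{7/8}\le M/2$, which is \eqref{goal}.
\end{proof}

\section{The approximation}\label{secapp}

\begin{proof}[Proof of Theorem \ref{LlogL}(b)]
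By \eqref{dinilog}, part (a) applies, so $u$ is locally bounded. Fix $B_{2R}\Subset\Omega$ with $R\le1$, and let $F_j$ be the mollification of $F$ in the variable $x$ at scale $1/j$. For large $j$, $F_j$ satisfies (L1)--(L3) in $B_{2R}$ with the same data. It also satisfies (L3) with a modulus $C_jr$. Let $u_j$ be the unique minimizer of $\int_{B_{2R}}F_j(x,Dv)\dx$ in $u+W^{1,1}_0(B_{2R})$. Truncation shows that $|u_j|\le\sup_{B_{2R}}|u|$, and comparison with $u$ bounds the energies uniformly in $j$.

By part (a), $Du_j\in L^s_{\loc}(B_{2R})$ for all finite $s$. A difference quotient $z=(u_j(\cdot+he)-u_j)/h$, $|e|=1$, solves $\operatorname{div}(\mathbb ADz+b)=0$, where $\mathbb A$ is symmetric and
\[
\frac{\nu\,\mathbb I}{1+|Du_j|+|Du_j(\cdot+he)|}\le\mathbb A\le\Lambda\mathbb I,\qquad|b|\le C_j\log(\mathrm e+|Du_j|).
\]
Lemma \ref{trud} bounds $z$ locally, uniformly in $h$. Hence $u_j\in W^{1,\infty}(B_R)$, and Proposition \ref{apriori} bounds $\|Du_j\|_{L^\infty(B_{R/2})}$ independently of $j$.

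Finally $|F_j-F|\le C\omega(1/j)(1+F)$, so $(u_j)$ is a minimizing sequence for $\mathcal F(\cdot,B_{2R})$ in $u+W^{1,1}_0(B_{2R})$. By (L1) it is weakly precompact in $W^{1,1}$. By lower semicontinuity and strict convexity its only limit point is $u$. Therefore $Du\in L^\infty(B_{R/2})$.
\end{proof}

\section{The examples}

It remains to prove the sharpness assertions in Theorem \ref{LlogL}. As in the linear examples of \cite{JMV}, we multiply a linear function by a radial factor. We work in the plane; for $n>2$ it suffices to add $\sum_{i>2}\Phi(\xi_i)$ to the integrands below and to keep $u$ independent of the new variables.

Let $\Phi(t)=\int_0^{|t|}\log(1+\tau)\,{\rm d}\tau$ and $r=|x|$. Let $\theta(r)>0$ be of class $C^1$, with $\theta\le\frac12$ near $0$ and $0\le r\theta'\le\theta$. Suppose that $b(r):=\int_r^1\theta(t)\,{\rm d}t/t\to\infty$ as $r\to0$. On a small ball centered at the origin define
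\[
u=(x_1+x_2)\big(\mathrm e^{b(r)}-1\big),\qquad\psi=(x_1-x_2)\,b(r),\qquad\Sigma=(-\psi_{x_2},\psi_{x_1}).
\]
Then $\operatorname{div}\Sigma=0$, $u_{x_i}>0$, $|Du|\approx\mathrm e^b\le Cr^{-1/2}$, and
\[
\Phi'(u_{x_i})=b+\log\Big(1-\theta\,\frac{(x_1+x_2)x_i}{r^2}\Big),\qquad\Sigma=(b,b)+\theta\,\frac{x_1-x_2}{r^2}\,(x_2,-x_1).
\]
Consequently the functions $g_i=\Phi'(u_{x_i})-\Sigma_i$ and $a_i=\Sigma_i/\Phi'(u_{x_i})$ satisfy
\begin{equation}\label{ex}
|g_i|+r|Dg_i|\le C\theta,\qquad|a_i-1|+r|Da_i|\le C\theta/b .
\end{equation}
Consider the two functionals
\[
\int\sum_i\big(\Phi(v_{x_i})-g_iv_{x_i}\big)\dx,\qquad\int\sum_ia_i(x)\,\Phi(v_{x_i})\dx .
\]
The integrands $\sum_i\Phi(\xi_i)$ and $\sum_ia_i\Phi(\xi_i)$ satisfy (L1) and (L2), and for both functionals the Euler--Lagrange equation at $u$ reads $\operatorname{div}\Sigma=0$. As $|\Sigma|\le C\log(1/r)$, this equation can be tested, by mollification, with every compactly supported $\varphi$ such that $D\varphi\in L\log L$. By convexity, $u$ is a local minimizer of both functionals.

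If $\theta\equiv\frac12$, then $|Du|\approx r^{-1/2}\notin L^4_{\loc}$. By \eqref{ex}, $g$ is bounded and the $a_i$ have modulus of continuity $C/\log(1/r)$. This gives the two counterexamples to (a). The first of them also shows that Theorem \ref{nogap}(b) fails without (G2).

If $\omega$ is concave and $\int_0^1\omega(r)\,{\rm d}r/r=\infty$, take $\theta(r)=\frac1r\int_0^r\omega(t)\,{\rm d}t$. Then $\omega/2\le\theta\le\omega$ and $r\theta'=\omega-\theta$, so $\theta$ is admissible. Since $b\to\infty$ and $\omega(r)/r$ is nonincreasing, \eqref{ex} shows that the second integrand satisfies (L3) with the modulus $\omega$ on a sufficiently small ball. Yet $|Du|\approx\mathrm e^b$ is unbounded. This completes the proof of Theorem \ref{LlogL}. \qed

\end{document}
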